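\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\ok}{\overline{k}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\AJ}{AJ}

\begin{document}

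\title[Twisted Jacobians and stable rationality]{Twisted Jacobians and stable rationality\\over non-closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benoist and Wittenberg showed that the geometrically rational threefold $s^2-\alpha t^2=F$ is not rational if $\alpha$ is not a square and $F$ defines a smooth plane curve of even degree $\geq 4$. We prove, over any field of characteristic $0$, that it is not stably rational if $F$ is generic of degree $\geq 6$. This applies to positive polynomials over $\R$. There, the obstruction disappears in degree $4$: we show that all smooth positive quartics give rise to universally $\CH_0$-trivial threefolds.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over a field $k$ is \textit{stably $k$-rational} if $X\times\bP^r_k$ is $k$-rational for some $r$. It is then retract $k$-rational, which in turn implies that it is \textit{universally $\CH_0$-trivial}: the degree map $\CH_0(X_l)\to\Z$ is bijective for all field extensions $k\subset l$ (see \cite[Lemme 1.5]{CTP16}). We study these properties for varieties that become rational over an algebraic closure $\ok$ of $k$.

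Benoist and Wittenberg \cite{BW} discovered that the Clemens--Griffiths method can disprove the $k$-rationality of such varieties. Suppose that $k$ has characteristic $0$, let $\alpha\in k^*\setminus(k^*)^2$, and let $F$ be a form of degree $2d$ defining a smooth curve $C\subset\bP^2_k$. They consider the smooth projective conic bundle
\begin{equation}\label{eqX}
X_{\alpha,F}:=\{s^2-\alpha t^2=u^2F\}\subset\bP_{\bP^2_k}\big(\sO(-d)\oplus\sO(-d)\oplus\sO\big).
\end{equation}
It is $k(\sqrt{\alpha})$-rational. Its intermediate Jacobian is the quadratic twist by $\alpha$ of the Jacobian $J(C)$. If $d\geq 2$, this twist is not a Jacobian, so that $X_{\alpha,F}$ is not $k$-rational \cite[Corollary 3.6]{BW}.

This argument and its refinements \cite{HT,BW2,KP} give no information on stable rationality. In fact, Tschinkel and Zhang \cite{TZ} have found stably rational threefolds to which the refined obstructions apply. Our main result is that the examples of \cite{BW} are stably irrational as soon as $d\geq 3$ and $F$ is \textit{generic}, by which we mean that its coefficients are algebraically independent over $\Q$.

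\begin{thm}[Theorem \ref{thstable}]\label{thA}
Let $k$ be a field of characteristic $0$, let $\alpha\in k^*\setminus(k^*)^2$ and let $F$ be a generic ternary form of degree $2d\geq 6$ over $k$. Then $X_{\alpha,F}$ is not universally $\CH_0$-trivial. In particular, it is neither stably nor retract $k$-rational.
\end{thm}

The hypotheses are preserved by every extension of $k$ in which $\alpha$ remains a non-square. So $X_{\alpha,F}$ is stably rational over an extension of $k$ if and only if that extension contains $\sqrt\alpha$.

\vspace{1em}

This matters most when $k=\R$. Take $\alpha=-1$, suppose that $F$ is positive on $\R^3\setminus\{0\}$, and write $X_F:=X_{-1,F}$. Then $X_F(\R)$ is diffeomorphic to the real locus of a smooth projective $\R$-rational variety, and all unramified cohomology groups of $X_F$ are trivial \cite[Propositions 5.1 and 5.3]{BW}. Voisin's specialization method \cite{Voisin15} is of no help, as noted in \cite[\S1]{BW}, because $-1$ is a square in the residue field of any non-trivial valuation of $\R$. Degeneration arguments do produce stably irrational varieties over non-archimedean real closed fields, by work of Benoist and Pirutka \cite{BP} and of Colliot-Th\'el\`ene, Pirutka and Scavia \cite{CTPS}. In the other direction, Colliot-Th\'el\`ene and Pirutka \cite{CTP24} proved that many real quadric surface bundles are universally $\CH_0$-trivial.

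Benoist and Wittenberg left open whether their main example, which is $X_F$ for a positive quartic $F$, is stably rational, retract rational, or universally $\CH_0$-trivial \cite[Remark 5.6]{BW}. We answer the last question, and find that degree $4$ behaves differently from all higher degrees.

\begin{thm}[Theorems \ref{thstable} and \ref{thquartic}]\label{thB}
Let $F$ be a positive real ternary form of degree $2d$ that defines a smooth curve.
\begin{enumerate}[(i)]
\item If $d\leq 2$, then $X_F$ is universally $\CH_0$-trivial.
\item If $d\geq 3$ and $F$ is generic, then $X_F$ is not universally $\CH_0$-trivial. For each $d\geq 3$, these threefolds fall into uncountably many stable birational equivalence classes over $\R$.
\end{enumerate}
\end{thm}

We do not decide stable or retract rationality when $d=2$. Nor does our method give examples as in (ii) with algebraic coefficients.

\vspace{1em}

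Voisin \cite[Theorem 4.1]{Voisin17} showed that the universal $\CH_0$-triviality of a complex threefold forces the minimal curve class of its intermediate Jacobian to be algebraic. Engel, de Gaay Fortman and Schreieder \cite{EGFS} used this criterion to treat very general cubic threefolds. For $X_{\alpha,F}$, the minimal class is algebraic over $\ok$, being the class of $C$. What we prove is that it cannot be represented over $k$.

\begin{thm}[Theorem \ref{thtwist}]\label{thC}
Let $C$ be a generic plane curve of degree $n\geq 5$ over a field $k$ of characteristic $0$, and let $A$ be a non-trivial quadratic twist of $J(C)$. No odd multiple of the minimal class is the class of a $1$-cycle on $A$ defined over $k$.
\end{thm}

For $n=4$ and $k=\R$, the minimal class is algebraic, by a theorem of de Gaay Fortman \cite{dGF}. So the bound on $n$ is sharp. His theorem is the starting point of our proof of Theorem \ref{thB} (i), given in Section \ref{secreal}.

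To prove Theorem \ref{thC}, we degenerate $C$ to the union of a plane quartic $Q$ and of a residual curve $G$, and we specialize $1$-cycles from $J(C)$ to $J(Q)$. Reductions to genus $3$ go back to Ceresa \cite{Ceresa}. The difficulty is that a cycle on $J(C)$ is only defined over an uncontrolled cover of the space of plane curves, so that its specialization might depend on a choice of branch. The new point, established in Section \ref{secspe}, is that it does not. Indeed, $G$ moves in a pencil, and the inverse image of a line in an irreducible cover of projective space is connected. The specialized cycle is therefore invariant, modulo algebraic equivalence, under the whole monodromy of plane quartics. In Section \ref{sectwist}, we derive a parity obstruction from the fact, due to Morita \cite{Morita}, that the class of the Ceresa cycle in the cohomology of the mapping class group is not divisible by $2$. Section \ref{secconic} contains the application to conic bundles.

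\subsection*{Notation and conventions}
All fields have characteristic $0$, and $\Gamma_k$ is the absolute Galois group of $k$. A plane curve is \textit{generic} if it is defined by a generic form.

If $J$ is an abelian variety over an algebraically closed field, $A_1(J)$ is its group of $1$-cycles modulo algebraic equivalence. This group is unchanged by extensions of algebraically closed fields, and translations act trivially on it. We set $z^-:=[-1]_*z$. If $B$ and $C$ are smooth projective curves with $C$ connected, a morphism $f:B\to\Pic(C)$ thus has a class $f_*[B]\in A_1(J(C))$. The Abel--Jacobi embedding gives a class $[C]$, whose homology class is the \textit{minimal class}. The principal polarization of $J(C)$ is denoted by $\theta$. Betti cohomology has rational coefficients unless otherwise stated.

\section{Specialization of one-cycles}\label{secspe}

In this section, we fix $n\geq 5$ and prove the following theorem.

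\begin{thm}\label{thspe}
One can associate with every generic plane curve $C$ of degree $n$ over $\bC$ and every smooth plane quartic $Q$ over $\bC$ a homomorphism
$$\spe_{C,Q}:A_1(J(C))\to A_1(J(Q))$$
in such a way that the following hold for all $z\in A_1(J(C))$.
\begin{enumerate}[(i)]
\item One has $\spe_{C,Q}(z^-)=\spe_{C,Q}(z)^-$.
\item If $z$ is homologous to $m[C]$, then $\spe_{C,Q}(z)$ is homologous to $m[Q]$.
\item If $\sigma,\sigma'\in\Aut(\bC)$ agree on $\oQ$, then $\spe_{\sigma C,\sigma'Q}(\sigma z)=\sigma'(\spe_{C,Q}(z))$.
\end{enumerate}
\end{thm}

The essential feature is that $\sigma$ and $\sigma'$ are allowed to differ in (iii).

\subsection{Curves in Jacobians}\label{pardiv}
Let $B$ and $C$ be smooth projective connected complex curves. A divisor on $B\times C$ is \textit{fibral} if it is linearly equivalent to a linear combination of fibers of the two projections. A divisor $D$ induces a morphism $f_D:B\to\Pic(C)$. This identifies divisors modulo fibral divisors with morphisms $B\to J(C)$ up to translation. Set
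$$\gamma(D):=\pr_{23*}(\pr_{12}^*D\cdot\pr_{13}^*D)\in\Pic(C\times C).$$
The K\"unneth component of $\gamma(D)$ in $H_1(C)\otimes H_1(C)$ is the image of that of the diagonal of $B$. It therefore corresponds to the homology class of $f_{D*}[B]$ in $H_2(J(C))=\bigwedge^2H_1(C)$. A divisor on $C\times C$ is fibral exactly when this K\"unneth component vanishes. Hence
\begin{equation}\label{homcrit}
\textstyle\sum n_if_{D_i*}[B_i]\text{ is homologous to }m[C]\iff\sum n_i\gamma(D_i)-m\Delta_C\text{ is fibral.}
\end{equation}

\subsection{Specialization along an arc}
Fix $C$ and $Q$ as in Theorem \ref{thspe}, and let $\bP$ be the projective space of plane curves of degree $n$. A point of $\bP(\bC)$ is \textit{admissible} if it has the form $Q+G$ with $Q\not\subset G$. Below, $K\subset\bC$ denotes a finitely generated extension of $\oQ$ over which $C$ is defined, as well as the finitely many curves, divisors and linear equivalences under consideration. An \textit{arc} is a $\oQ$-embedding $\iota:K\to\bC((t))$ such that the limit of the plane curve $\iota(C)$ at $t=0$ is admissible.

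Arcs exist for every $K$. Indeed, let $W$ be a smooth projective variety over $\oQ$ with function field $K$ on which $C$ defines a morphism $W\to\bP$. This morphism is surjective, as $C$ is generic. Pick a point of $W(\bC)$ with admissible image, and send local coordinates at this point to algebraically independent elements of $t\bC[[t]]$.

Let $\iota$ be an arc, let $\sC\subset\bP^2_{\bC[[t]]}$ be the closure of $\iota(C)$ and let $Q+G$ be its special fiber. The scheme $\sC^\circ:=\sC\setminus G$ is smooth over $\bC[[t]]$, with special fiber $Q^\circ:=Q\setminus G$. Let $B$ and $D$ be as in \S\ref{pardiv}. Choose a regular projective model $\sB$ of $\iota(B)$ over $\bC[[t]]$. Let $B_j$ be the normalizations of the components of its special fiber, and let $m_j$ be their multiplicities. The closure $\overline D$ of $\iota(D)$ in the regular scheme $\sB\times\sC^\circ$ restricts to a divisor on $Q^\circ_{\bC(B_j)}$. Viewed as a divisor on $Q_{\bC(B_j)}$, it defines a morphism $f_j:B_j\to\Pic(Q)$. We set
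$$\spe_\iota(B,D):=\sum_jm_jf_{j*}[B_j]\in A_1(J(Q)).$$
This does not depend on $\sB$, since blowing up a point only adds a rational component, on which $f_j$ is constant.

\begin{lem}\label{lemarc}
\begin{enumerate}[(i)]
\item The class $\spe_\iota(B,D)$ is unchanged if one adds a fibral divisor to $D$, and $\spe_\iota(B,-D)=\spe_\iota(B,D)^-$.
\item If $\sum n_if_{D_i*}[B_i]$ is homologous to $m[C]$, then $\sum n_i\spe_\iota(B_i,D_i)$ is homologous to $m[Q]$.
\end{enumerate}
\end{lem}

\begin{proof}
The morphisms $f_j$ are additive in $D$. To prove (i), it suffices to show that they are constant if $D$ is fibral. The components of the special fiber of $\sB\times\sC^\circ$ are pulled back from $\sB$. So if $D$ is fibral, $\sO(\overline D)$ is a tensor product of line bundles pulled back from $\sB$ and from $\sC^\circ$. Its restriction to $Q^\circ_{\bC(B_j)}$ then comes from $Q^\circ$. As $Q\setminus Q^\circ$ is a finite set of complex points, $f_j$ is constant.

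Since $\sB$ is proper, the formula defining $\gamma(D)$ also defines a class $\gamma(\overline D)\in\Pic(\sC^\circ\times\sC^\circ)$. By \cite[\S\S20.1--20.3]{Fulton}, it restricts on $Q^\circ\times Q^\circ$ to $\sum_jm_j\gamma(D^{(j)})$, where $D^{(j)}$ is any divisor on $B_j\times Q$ whose class extends the pull-back of $\sO(\overline D)$ to $B_j\times Q^\circ$. The special fiber of $\sC^\circ\times\sC^\circ$ is an integral principal divisor, so restriction to the generic fiber is bijective on Picard groups. Consequently, the relation on the right of (\ref{homcrit}) specializes to the analogous relation on $Q^\circ\times Q^\circ$. The kernel of $\Pic(Q\times Q)\to\Pic(Q^\circ\times Q^\circ)$ consists of fibral classes, and (ii) follows from (\ref{homcrit}) applied to $Q$.
\end{proof}

\subsection{Independence of the arc}
Fix $e\geq 1$. The generic point of an integral curve $Z\subset\Sym^e\bP^2_{\bC}$ is an effective zero-cycle on $\bP^2_{\bC(Z)}$. The part of this zero-cycle that is supported on $Q$ defines a morphism from the normalization of $Z$ to $\Pic(Q)$. Let $\varepsilon(Z)\in A_1(J(Q))$ be its class, and extend $\varepsilon$ linearly to $1$-cycles. Let $\Chow$ be the Chow variety of effective $1$-cycles of some fixed degree on $\Sym^e\bP^2$ (see \cite[I.3]{Kollar}).

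\begin{prop}\label{propconn}
Let $W\subset(\bP\times\Chow)_{\bC}$ be an irreducible closed subvariety that dominates $\bP_{\bC}$. Assume that $\zeta$ is supported on $\Sym^eC'$ for all $(C',\zeta)\in W(\bC)$. Then $\varepsilon(\zeta)$ takes the same value at all points $(C',\zeta)\in W(\bC)$ such that $C'$ is admissible.
\end{prop}

\begin{proof}
Among the curves $G$ of degree $n-4\geq 1$, those that contain $Q$ form a (possibly empty) linear subspace of codimension $h^0(Q,\sO(n-4))\geq 3$. Any two admissible points are therefore joined by a chain of two lines made of admissible points. The inverse image in $W$ of such a line is connected, by the connectedness theorem \cite[Theorem 2.1]{FL}. So it suffices to show that $\varepsilon(\zeta_b)$ is independent of $b$ when $b\mapsto(Q+G_b,\zeta_b)$ is a morphism from a smooth projective connected curve $B'$ to $W$ such that no $G_b$ contains $Q$.

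The $\zeta_b$ are the fibers of an effective $2$-cycle on $B'\times\Sym^e\bP^2$ whose components dominate $B'$. By linearity, we may treat these components separately. After resolving singularities, we have $\zeta_b=\phi_*g^*[b]$ for a smooth projective connected surface $\Sigma$ and morphisms $g:\Sigma\to B'$ and $\phi:\Sigma\to\Sym^e\bP^2$. At the generic point of $\Sigma$, write $\phi=\phi'+\phi''$, where $\phi'$ is the part supported on $Q$. After blowing up $\Sigma$, both $\phi'$ and $\phi''$ are morphisms to symmetric powers, and $\phi'$ induces a morphism $f:\Sigma\to\Pic(Q)$.

The zero-cycle $\phi''(x)$ is supported on $G_{g(x)}$ for general $x\in\Sigma$, hence for all $x$. Along any component of $g^{-1}(b)$, the part of $\phi''$ supported on $Q$ thus lies in the finite set $Q\cap G_b$, and is constant. It follows that $\varepsilon(\zeta_b)=f_*g^*[b]$. The class of this cycle modulo algebraic equivalence does not depend on $b$.
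\end{proof}

\begin{proof}[Proof of Theorem \ref{thspe}]
Let $f:B\to J(C)$ be a morphism from a smooth projective connected curve. For $e\gg0$, the variety $\Sym^eC$ is a projective bundle over $\Pic^e(C)\simeq J(C)$, so $f$ lifts to $\phi:B\to\Sym^eC$. Let $D$ be the corresponding effective divisor on $B\times C$, and view $\zeta:=\phi_*[B]$ as a $1$-cycle on $\Sym^e\bP^2$.

Let $\iota$ be an arc and let $(Q+G,\zeta_0)$ be the limit of $\iota(C,\zeta)$. We claim that
\begin{equation}\label{speps}
\spe_\iota(B,D)=\varepsilon(\zeta_0).
\end{equation}
Choose $\sB$ so that $\iota(\phi)$ extends to a morphism $\phi:\sB\to\Sym^e\bP^2$. Then $\zeta_0=\sum_j m_j\phi_*[B_j]$. Over the local ring of $\sB$ at the generic point $\eta_j$ of $B_j$, the closure of $\iota(D)$ in $\bP^2$ is finite and flat, and the cycle of its special fiber is $\phi(\eta_j)$. The part of $\phi(\eta_j)$ on $Q^\circ$ is the divisor defining $f_j$, and the part on $Q\cap G$ is constant. This proves (\ref{speps}).

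For every arc, the limit $(Q+G,\zeta_0)$ lies on the smallest closed subvariety $W$ of $\bP\times\Chow$ that is defined over $\oQ$ and contains $(C,\zeta)$. As $C$ is generic, $W_{\bC}$ satisfies the hypotheses of Proposition \ref{propconn}. Hence $\spe_\iota(B,D)$ does not depend on $\iota$. Since arcs exist for arbitrarily large $K$, it does not depend on $K$, nor, by Lemma \ref{lemarc} (i), on the lift $\phi$. It vanishes if $f$ is constant. By (\ref{speps}), it is multiplied by the degree if $B$ is replaced by a finite cover. We obtain a homomorphism $\spe_{C,Q}$ on the group of $1$-cycles of $J(C)$ that sends $f_*[B]$ to $\spe_\iota(B,D)$.

Algebraically trivial cycles are generated by the cycles $f_*g^*([b]-[b'])$, where $g:\Sigma\to B'$ is a morphism from a smooth projective connected surface onto a smooth curve and $f:\Sigma\to J(C)$ is a morphism. After blowing up $\Sigma$, we lift $f$ to $\phi:\Sigma\to\Sym^eC$. The points $(C,\phi_*g^*[b])$, for $b\in B'(\bC)$, form an irreducible subvariety of $(\bP\times\Chow)_{\bC}$. Its closure over $\oQ$ satisfies the hypotheses of Proposition \ref{propconn}. By (\ref{speps}), the class $\spe_{C,Q}(f_*g^*[b])$ is independent of $b$. So $\spe_{C,Q}$ factors through $A_1(J(C))$.

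Assertions (i) and (ii) follow from Lemma \ref{lemarc}. To prove (iii), let $\sigma'$ act on $\bC((t))$ through the coefficients. If $\iota$ is an arc for $(C,Q)$, then $\sigma'\circ\iota\circ\sigma^{-1}:\sigma(K)\to\bC((t))$ is $\oQ$-linear, and is an arc for $(\sigma C,\sigma'Q)$. Using it to compute $\spe_{\sigma C,\sigma'Q}(\sigma z)$ yields the conjugate by $\sigma'$ of the computation of $\spe_{C,Q}(z)$.
\end{proof}

\section{Twists of generic Jacobians}\label{sectwist}

We now study the monodromy-invariant cycles that Theorem \ref{thspe} produces in genus $3$, and we prove Theorem \ref{thC}.

\subsection{The Johnson homomorphism}
Let $\Mod_3$ be the mapping class group of a closed oriented surface of genus $3$, let $H$ be the first integral homology group of this surface, and let $\mathcal I_3$ be the kernel of $\Mod_3\to\mathrm{Sp}(H)$. The group $T:=(\bigwedge^3H)/(\theta\wedge H)$ is torsion-free, and $T\otimes\Q$ is an absolutely irreducible representation of the symplectic group. Set $T_2:=T\otimes\Z_2$. We use two classical facts.

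\begin{enumerate}[(a)]
\item The Johnson homomorphism $\tau:\mathcal I_3\to T$ is surjective and equivariant, and it induces an isomorphism $H_1(\mathcal I_3,\Q)\simeq T\otimes\Q$. Let $a$ and $a'$ be disjoint non-separating simple closed curves that together bound a subsurface of genus~$1$, with Dehn twists $t_a$ and $t_{a'}$. Then $\tau(t_at_{a'}^{-1})=\pm a\wedge a_1\wedge b_1$, where $(a_1,b_1)$ is a symplectic pair in this subsurface \cite{Johnson1,Johnson3}. This element is not in $2T$.
\item The Abel--Jacobi invariant of the Ceresa cycle $[Q]-[Q]^-$ over the moduli stack $\mathcal M_3$ defines a class $\nu\in H^1(\Mod_3,T)$ whose restriction to $\mathcal I_3$ is $\pm2\tau$ (\cite[(6.3)]{Hain}, see also \cite[\S1]{HR}).
\end{enumerate}

The next lemma is contained in the work of Morita \cite{Morita}. We give a proof because the factor $2$ is crucial.

\begin{lem}\label{lemMorita}
The quotient of $H^1(\Mod_3,T_2)$ by its torsion subgroup is a free $\Z_2$-module with basis $\nu$.
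\end{lem}

\begin{proof}
Let $c:\Mod_3\to T_2$ be a cocycle. Its restriction to $\mathcal I_3$ is an equivariant homomorphism, hence equals $r\tau$ for some $r\in\Z_2$, by (a) and Schur's lemma. If $r=0$, the class of $c$ comes from $H^1(\mathrm{Sp}(H),T_2)$. This group is killed by $2$, because the central element $-1$ acts by $-1$. In view of (b), it remains to show that $r$ is always even.

Let $j\in\Mod_3$ be a hyperelliptic involution and set $v:=c(j)$. As $j$ acts on $T$ by $-1$, one has
\begin{equation}\label{cocycle}
c(jhj)=v-hv-c(h)\quad\text{for all }h\in\Mod_3.
\end{equation}
So the image of $v$ in $T/2T$ is fixed by the centralizer of $j$. This centralizer acts on $H/2H$ through its surjection onto the group $\mathfrak S_8$ of permutations of the Weierstrass points, and $H/2H$ is the space of vectors of even weight in $\mathbb F_2^8$ modulo $(1,\dots,1)$. The product of a $3$-cycle and of a disjoint $5$-cycle acts on it semisimply. Its eigenvalues are the two primitive cube roots and the four primitive fifth roots of unity. No three of these have product $1$, so this element fixes no non-zero vector of $T/2T$. Thus $v\in2T_2$.

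A simple closed curve on the sphere that separates the branch points into two sets of four lifts to a pair of curves $a$ and $a'=j(a)$ as in (a). By (\ref{cocycle}),
$$r\tau(t_at_{a'}^{-1})=c(t_a)-c(jt_aj)=2c(t_a)+t_av-v\in2T_2.$$
It follows from (a) that $r$ is even.
\end{proof}

\subsection{The generic quartic}
Let $Q$ be the plane quartic defined by a generic form. Let $K_0$ and $K_1$ be the fields generated by the $15$ coefficients of this form over $\Q$ and over $\oQ$. Set $J:=J(Q)_{\overline{K}_0}$. Let $I\subset A_1(J)$ be the group of classes that are homologically trivial and $\Gamma_{K_1}$-invariant. It contains $[Q]-[Q]^-$, and $\Gamma_{K_0}$ acts on it.

\begin{prop}\label{propkappa}
There is a $\Gamma_{K_0}$-invariant homomorphism $\kappa:I\to\Z_2$ such that $\kappa([Q]-[Q]^-)=1$ and $\kappa(w^-)=-\kappa(w)$ for all $w\in I$.
\end{prop}

\begin{proof}
Let $S$ be the smooth variety over $\oQ$ that parametrizes curves of genus $3$ together with a basis of their regular differentials. Taking residues identifies the space of smooth quartic forms with the non-hyperelliptic locus of $S$, so that $K_1=\oQ(S)$. As $S\to\mathcal M_3$ is a $\mathrm{GL}_3$-torsor, the map $\pi_1(S(\bC))\to\Mod_3$ is surjective with central kernel. Since $T_2$ has no non-zero invariant vector, it follows that
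\begin{equation}\label{H1S}
H^1(S,T_2)=H^1(\Mod_3,T_2).
\end{equation}
Here and below, we identify $T_2$ with $H^3(J,\Z_2(2))/(\theta\smile H^1(J,\Z_2(1)))$.

Let $K'$ run over the finite extensions of $K_1$. The $2$-adic Abel--Jacobi map (see \cite{Jannsen}) gives a $\Gamma_{K_0}$-equivariant homomorphism $\AJ$ from the group of homologically trivial $1$-cycles on $J$ to $\varinjlim H^1(K',T_2)$. The image of $\Gamma_{K'}$ in $\mathrm{Sp}_6(\Z_2)$ is open, so $T_2\otimes\Q$ is an irreducible $\Gamma_{K'}$-module without invariants. This has two consequences.

First, $\AJ$ kills algebraically trivial cycles. Indeed, the map $H^1(B,\Z_2(1))\to T_2$ induced by a correspondence from a curve $B$ is either zero or rationally surjective. It is not rationally surjective, because the primitive part of $H^3(J)$ has non-zero classes of Hodge type $(3,0)$. Second, by the inflation-restriction sequence, the $\Gamma_{K_1}$-invariant part of $\varinjlim H^1(K',T_2)$ is $H^1(K_1,T_2)$. We thus get a homomorphism $\AJ:I\to H^1(K_1,T_2)$.

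Its image lies in $H^1(S,T_2)$. To see this, let $w\in I$. A non-zero multiple $Nw$ is represented by a cycle defined over $K_1$, which extends to the universal Jacobian over $S$. Hence $N\AJ(w)\in H^1(S,T_2)$. The restriction of $\AJ(w)$ to the kernel of $\Gamma_{K_1}\to\pi_1(S)$ is then a homomorphism to $T_2$ killed by $N$. It vanishes, as $T_2$ is torsion-free.

By (\ref{H1S}) and Lemma \ref{lemMorita}, there is a unique $\kappa(w)\in\Z_2$ such that
$$\AJ(w)-\kappa(w)\AJ([Q]-[Q]^-)$$
is torsion. This characterization shows that $\kappa$ is $\Gamma_{K_0}$-invariant, since $\Gamma_{K_0}$ fixes $[Q]-[Q]^-$. Finally, $[-1]$ acts on $H^3(J,\Z_2(2))$ by $-1$.
\end{proof}

\subsection{Quadratic twists}\label{partwist}
Let $C$ be a smooth projective geometrically connected curve over $k$, and let $A$ be the quadratic twist of $J(C)$ by $\alpha\in k^*$. Then $A_1(A_{\ok})$ is the group $A_1(J(C)_{\ok})$ with a modified Galois action: $\sigma\in\Gamma_k$ acts by $z\mapsto\sigma z$ if it fixes $\sqrt\alpha$, and by $z\mapsto(\sigma z)^-$ otherwise. The following statement implies Theorem \ref{thC}.

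\begin{thm}\label{thtwist}
Assume that $C$ is a generic plane curve of degree $n\geq5$ and that $\alpha\notin(k^*)^2$. If $z\in A_1(A_{\ok})^{\Gamma_k}$ is homologous to $m[C]$, then $m$ is even.
\end{thm}

\begin{proof}
Choose $\sigma\in\Gamma_k$ that does not fix $\sqrt\alpha$. Then $\sigma C=C$, and $\sigma z=z^-$ in $A_1(J(C)_{\ok})$. These data and this relation are defined over a countable algebraically closed $\sigma$-stable subfield of $\ok$, which we embed in $\bC$. Let $Q$ be a complex plane quartic whose coefficients are algebraically independent over this subfield. Extend $\sigma$ to an automorphism of $\bC$ that fixes these coefficients. Set
$$y:=\spe_{C,Q}(z)\quad\text{and}\quad w:=y-m[Q].$$

Apply Theorem \ref{thspe} (iii) to the pairs $(\mathrm{Id},\sigma')$ with $\sigma'\in\Aut(\bC/K_1)$. It shows that $y$ is $\Gamma_{K_1}$-invariant. By Theorem \ref{thspe} (ii), we deduce that $w\in I$. Applying Theorem \ref{thspe} (iii) to the pair $(\sigma,\sigma)$, and then Theorem \ref{thspe} (i), gives $\sigma y=y^-$. As $\sigma[Q]=[Q]$, this reads
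$$m([Q]-[Q]^-)=w^--\sigma w.$$
By Proposition \ref{propkappa}, one has $m=-2\kappa(w)$ in $\Z_2$.
\end{proof}

\section{Stably irrational conic bundles}\label{secconic}

In this section, we write $X:=X_{\alpha,F}$, we let $p:X\to\bP^2_k$ be the projection, and we let $A$ be the twist of $J(C)$ by $\alpha$. When using Betti cohomology, we assume that $\ok\subset\bC$.

\subsection{Families of curves}\label{parfam}
Set $w:=s+\sqrt\alpha\,t$ and $\overline w:=s-\sqrt\alpha\,t$. Over $\ok$, the divisor $p^*C$ is the sum of $\Pi:=\{F=w=0\}$ and of $\overline\Pi:=\{F=\overline w=0\}$. The variety $X_{\ok}$ is the blow-up of a $\bP^1$-bundle over $\bP^2_{\ok}$ along a copy of $C_{\ok}$, with exceptional divisor $\Pi$ (see \cite[proof of Proposition 3.4]{BW}). Consequently, it has Picard rank $3$, and pulling back to $\Pi$ and pushing forward gives an isomorphism $\chi:H^1(C)\to H^3(X)$ such that
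\begin{equation}\label{cup}
\int_X\chi(x)\smile\chi(y)=-\int_Cx\smile y.
\end{equation}

Let $B$ be a smooth projective curve over $k$ and let $z\in\CH^2(B\times X)$. Restricting $z$ to $B_{\ok}\times\Pi$ and pushing forward gives a divisor class on $B_{\ok}\times C_{\ok}$. We get a morphism $f_z:B_{\ok}\to\Pic(C_{\ok})$ such that $f_z^*x=z^*\chi(x)$ for all $x\in H^1(C)$. The sum of this divisor class and of the one obtained from $\overline\Pi$ is the restriction of $p_*z\in\Pic(B\times\bP^2)$, which is fibral. So replacing $\Pi$ with $\overline\Pi$ changes $f_z$ into $-f_z$, up to translations. By \S\ref{partwist},
\begin{equation}\label{invariant}
f_{z*}[B_{\ok}]\in A_1(A_{\ok})^{\Gamma_k}.
\end{equation}

\subsection{The obstruction}
The next proof is Voisin's \cite[Theorem 4.1]{Voisin17}, carried out over $k$.

\begin{prop}\label{propVoisin}
Suppose that there are a divisor $D\subset X$ and a class $Z\in\CH^3(X\times X)$ supported on $D\times X$ such that $Z^*$ is the identity of $H^3(X)$. Then some element of $A_1(A_{\ok})^{\Gamma_k}$ is homologous to $[C]$.
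\end{prop}

\begin{proof}
Let $\pi:X'\to X$ be a birational morphism, with $X'$ smooth and projective, such that the components $D_i$ of $\pi^{-1}(D)$ are smooth and meet transversally. The pull-back of $Z$ to $X'\times X$ is a sum of push-forwards of classes $Z_i\in\CH^2(D_i\times X)$. For $a\in H^3(X)$, set $a_i:=Z_i^*a\in H^1(D_i)$. Then $\pi^*a$ is the sum of the push-forwards of the $a_i$. Hence, for $a,b\in H^3(X)$,
$$\int_Xab=\sum_i\int_{D_i}c_1(\sO(D_i))\,a_ib_i+\sum_{i<l}\int_{D_i\cap D_l}\big((a_i+a_l)(b_i+b_l)-a_ib_i-a_lb_l\big).$$
By Bertini's theorem, $\sO(D_i)|_{D_i}$ is the class of a difference of smooth curves defined over $k$. The formula therefore takes the shape
$$\int_Xab=\sum_rn_r\int_{B_r}z_r^*a\smile z_r^*b$$
for some integers $n_r$, smooth projective curves $B_r$ over $k$ and classes $z_r\in\CH^2(B_r\times X)$. By (\ref{cup}), the class $-\sum_rn_rf_{z_r*}[B_{r,\ok}]$ is homologous to $[C]$. It is $\Gamma_k$-invariant by (\ref{invariant}).
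\end{proof}

\begin{thm}\label{thstable}
Assume that $\alpha\notin(k^*)^2$ and that $F$ is generic of degree $2d\geq6$.
\begin{enumerate}[(i)]
\item The variety $X_{\alpha,F}$ is not universally $\CH_0$-trivial.
\item Let $F'$ be any form of degree $2d$ over $k$ that defines a smooth curve $C'$. If $X_{\alpha,F}$ and $X_{\alpha,F'}$ are stably birational over $k$, then $J(C)_{\ok}$ and $J(C')_{\ok}$ are isogenous.
\end{enumerate}
\end{thm}

\begin{proof}
If $X$ is universally $\CH_0$-trivial, then $\Delta_X=X\times o+Z$ for a zero-cycle $o$ and a class $Z$ supported on $D\times X$ for some divisor $D$ \cite[Lemma 1.3]{ACTP}. This identity descends to a finitely generated subfield of $k$, so we may assume that $\ok\subset\bC$. As $X\times o$ acts trivially on $H^3(X)$, Proposition \ref{propVoisin} applies. This contradicts Theorem \ref{thtwist} and proves (i).

In (ii), we may again assume that $\ok\subset\bC$. Set $X':=X_{\alpha,F'}$. A stable birational equivalence gives correspondences $\gamma\in\CH^3(X\times X')$ and $\gamma'\in\CH^3(X'\times X)$ that induce inverse bijections on $\CH_0$ over every extension of $k$ (see \cite[Example 16.1.11]{Fulton}). Applying this to the generic point of $X$ shows that $Z:=\Delta_X-\gamma'\circ\gamma$ is supported on $D\times X$ for some divisor $D$. By Proposition \ref{propVoisin} and Theorem \ref{thtwist}, the action of $\gamma'\circ\gamma$ on $H^3(X)$ is non-zero. So there is a non-zero morphism of Hodge structures $H^1(C)\to H^1(C')$. The abelian variety $J(C)_{\ok}$ is simple, since the monodromy group of plane curves is Zariski dense in the symplectic group \cite[Th\'eor\`eme 5.10]{Weil1}. As $C$ and $C'$ have the same genus, their Jacobians are isogenous.
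\end{proof}

This also proves Theorem \ref{thB} (ii). Indeed, by the Torelli theorem, only countably many complex curves have their Jacobian in a given isogeny class, whereas generic positive forms of degree $2d\geq 6$ define uncountably many non-isomorphic curves.

\section{Real quartics}\label{secreal}

It remains to prove Theorem \ref{thB} (i). If $d=1$, then $X_F$ is birational to a smooth quadric with a real point, hence is $\R$-rational. From now on, $F$ is a positive quartic in $x_0,x_1,x_2$ that defines a smooth curve $C$. We set $X:=X_F$ and keep the notation of \S\ref{parfam}, with $k=\R$ and $\alpha=-1$.

\subsection{A cubic model}\label{parcubic}
We use the relation between these conic bundles and cubic threefolds with two conjugate nodes (see \cite[\S3]{CTZ}). Choose real coordinates such that $\{x_0=0\}$ is transverse to $C$. As $F$ is positive, one can write $F=\lambda\overline\lambda+x_0G$, where $\lambda\in\bC[x_1,x_2]$ is a quadratic form, $\lambda\overline\lambda$ is squarefree, and $G$ is a real cubic form. Let $v$ and $\overline v$ be conjugate complex coordinates, and define a real cubic threefold by
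$$Y:=\{x_0v\overline v+\overline\lambda v+\lambda\overline v=G\}\subset\bP^4_{\R}.$$
The substitution $w/u=\lambda+x_0v$ identifies $U:=X\cap\{ux_0\neq0\}$ with $Y\cap\{x_0\neq0\}$. Computing partial derivatives shows that the singular locus of $Y$ is $\{x_0=x_1=x_2=v\overline v=0\}$ and consists of two conjugate nodes. Let $V\to Y$ be their blow-up, let $E_1,E_2\subset V_{\bC}$ be the exceptional quadrics, and let $h$ be the hyperplane class.

The complements of $U_{\bC}$ in $X_{\bC}$ and in $V_{\bC}$ both consist of three rational surfaces. It follows that $V_{\bC}$ has Picard rank $3$, so that $h,E_1,E_2$ form a basis of $H^2(V)$. It also follows, by \cite[Corollaire 8.2.8]{Hodge3} and duality, that $H^3(X)$ and $H^3(V)$ are both identified with the image of $H^3_c(U)\to H^3(U)$, compatibly with cup products.

Let $l$ be the class of a line in $E_1$. Intersecting with $h$, $E_1$ and $E_2$ proves the last two of the following identities in $H^*(V)$, and the first is the adjunction formula:
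\begin{equation}\label{chern}
c_1(V)=2h-E_1-E_2,\qquad c_2(V)=4h^2,\qquad E_1^2=-2l.
\end{equation}

\subsection{Secant lines}
Let $B$ be a smooth projective geometrically connected real curve with function field $K$. A \textit{family of conics} over $B$ is a smooth projective geometrically connected curve $R_K\subset X_K$ of genus $0$ that meets $U_K$. Its closure is a cycle $z$ on $B\times X$. We call $\deg(f_z^*\theta)$ the \textit{degree} of the family.

Let $R$ be a smooth projective model of $R_K$ with morphisms $g:R\to B$ and $\phi:R\to V$. Let $S$ be a smooth projective threefold with a birational morphism to $\Sym^2_BR$. A general point of $S$ defines two points of $Y$, hence a line in $\bP^4$. We choose $S$ so that its rational maps to the Grassmannian of lines and to the Hilbert square $V^{[2]}$ are morphisms. Let $\mathcal L\to S$ be the resulting family of lines, and let $N$ be the degree of $\psi:\mathcal L\to\bP^4_{\R}$.

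The use of the Hilbert square to study zero-cycles on cubics is due to Voisin \cite{Voisin17}. Parity formulas for secants of surfaces in cubic fourfolds appear in \cite{Odd}.

\begin{prop}\label{propparity}
The integer $N$ has the same parity as the degree of the family.
\end{prop}

\begin{proof}
A line bundle $D$ on $V_{\bC}$ induces a tautological bundle $D^{[2]}$ of rank $2$ on $V^{[2]}_{\bC}$. Set $s_3:=(c_1^3-2c_1c_2)(h^{[2]})$. The linear forms that vanish at a general real point of $\bP^4$ give a map $\sO_S^4\to h^{[2]}|_S$. It fails to be surjective at $N$ reduced points and along the inverse images of $E_1^{[2]}$ and $E_2^{[2]}$. These three loci are disjoint. The last two are conjugate, so they contribute equally to the localized Porteous class \cite[\S14.4]{Fulton}. Hence
$$N\equiv\textstyle\int_Ss_3\pmod2.$$

Let $P$ be the blow-up of the diagonal of $V\times V$, with exceptional divisor $e$. It is a double cover of $V^{[2]}$. Let $Z$ be the pull-back to $P$ of the push-forward of $[S]$. The image of $Z$ in $V\times V$ is $\Gamma:=(\phi\times\phi)_*[R\times_BR]$. Denote by $D_1$ and $D_2$ the two pull-backs of $D$ to $P$. They agree on $e$, where we drop the index. The pull-back of $D^{[2]}$ to $P$ has Chern roots $D_1$ and $D_2-e$. Therefore
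$$2\textstyle\int_S(c_1c_2)(D^{[2]})=\Gamma\cdot(D_1^2D_2+D_1D_2^2)-3Z\cdot D^2e+Z\cdot De^2.$$
As $\Gamma$ is symmetric, we deduce that
\begin{equation}\label{wu}
Z\cdot De^2\equiv Z\cdot D^2e\pmod2.
\end{equation}

Set $\Sigma:=h_1^3+h_1^2h_2+h_1h_2^2+h_2^3$. On $P$, the class $s_3$ pulls back to $\Sigma-6h^2e+4he^2-e^3$. By \cite[Proposition 6.7 (a)]{Fulton}, the diagonal $\Delta_V$ pulls back to $c_2(V)e-c_1(V)e^2+e^3$. Add these two classes and intersect with $Z$. Using (\ref{chern}) and the fact that $E_1$ and $E_2$ are conjugate, we get
$$2\textstyle\int_Ss_3=\Gamma\cdot(\Sigma-\Delta_V)+2Z\cdot(he^2-h^2e+E_1e^2).$$
By (\ref{wu}), the integer $Z\cdot(he^2-h^2e)$ is even. So is $Z\cdot E_1e^2$, by (\ref{wu}) and since $E_1^2=-2l$. Thus
\begin{equation}\label{mod4}
2N\equiv\Gamma\cdot(\Sigma-\Delta_V)\pmod4.
\end{equation}

Write the class of $(g,\phi)_*[R]$ in $H^4(B\times V)$ as $1\otimes\beta+z_1+\mathrm{pt}\otimes\delta$. Here $\beta$ and $\delta$ are the classes of a $1$-cycle and of a divisor, both invariant under conjugation, and $z_1\in H^1(B)\otimes H^3(V)$. Then
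$$\Gamma\cdot\Sigma=2(\delta h^2)(\beta h)\quad\text{and}\quad\Gamma\cdot\Delta_V=2\delta\beta+z_1^2.$$
One has $\delta=ah+b(E_1+E_2)$, where $3a=\delta h^2$ and $b=-\delta l$ are integers. So the integer
$$(\delta h^2)(\beta h)-\delta\beta=2a(\beta h)-2b(\beta E_1)$$
is even. Hence (\ref{mod4}) becomes $2N\equiv z_1^2\pmod 4$. By \S\ref{parcubic}, we may compute $z_1^2$ on $B\times X$. There, (\ref{cup}) and the identity $f_z^*=z^*\circ\chi$ show that $z_1^2=\pm2\deg(f_z^*\theta)$.
\end{proof}

\begin{prop}\label{propodd}
If $X$ carries a family of conics of odd degree, then $X$ is universally $\CH_0$-trivial.
\end{prop}

\begin{proof}
By Proposition \ref{propparity}, the integer $N$ is odd. As $\psi_*\psi^*Y=NY$, some prime divisor of $\mathcal L$ dominates $Y$ with odd degree $m$. Let $L'$ be its function field, set $L:=\R(Y)$, and let $\eta\in Y(L)$ be the generic point. The image of this divisor in $S$ provides a line $\Lambda\subset\bP^4_{L'}$ through $\eta$, and an effective zero-cycle $y$ of degree $2$ on the fiber of $g$ above an $L'$-point of $B$. The image $\overline y$ of $y$ in $Y_{L'}$ lies on $\Lambda$. We claim that
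\begin{equation}\label{secant}
\eta+\overline y=\Lambda\cdot Y\quad\text{in }\CH_0(Y_{L'}).
\end{equation}
If $\Lambda\subset Y_{L'}$, both sides are represented by cycles of degree $3$ on $\Lambda$. Otherwise, the cycle $\Lambda\cdot Y$ contains $\overline y$, by specialization from the generic point of $S$. Its third point is $\eta$, which does not lie on the image of $R$. This proves the claim.

The right side of (\ref{secant}) is the class cut out by any real line. If $y$ lies on a smooth fiber of $g$, it is linearly equivalent on this fiber to the restriction of $-K_R$. So in all cases, $y$ is rationally equivalent to a cycle supported on the union of the singular fibers and of a fixed canonical divisor of $R$. Pushing (\ref{secant}) forward to $L$, we see that the class $m\eta\in\CH_0(Y_L)$ is supported on a real curve. By the localization sequence, $m\eta\in\CH_0(V_L)$ is supported on the union of a real curve and of $E_1\cup E_2$. As the $E_i$ are complex quadrics, there are a smooth projective real curve $M$ and a morphism $M\to V$ such that $m\eta$ comes from $\Pic(M_L)$.

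Fix $o\in V(\R)$. A line bundle on $M_L$ extends to $M\times V$. The induced morphism from $V$ to the Picard scheme of $M$ is constant, because $V_{\bC}$ is rational. So the line bundle comes from its restriction to $M\times\{o\}$. It follows that $m\eta$ comes from $\CH_0(V)$, and specializing at $o$ gives $m(\eta-o)=0$. On the other hand, $2(\eta-o)=0$ since $V_{\bC}$ is rational. Hence $\eta=o$ in $\CH_0(V_L)$. By \cite[Lemma 1.3]{ACTP}, the variety $V$ is universally $\CH_0$-trivial, and so is $X$.
\end{proof}

\subsection{Construction of families of conics}
We now lift real curves from $A$ to families of conics.

\begin{prop}\label{proplift}
Let $B$ be a smooth projective geometrically connected real curve and let $f:B\to A$ be a morphism. Then $X$ carries a family of conics over $B$ of degree $\deg(f^*\theta)$.
\end{prop}

\begin{proof}
If $\xi\in J(C)(\bC)$ is non-zero, then $h^0(\xi(1))=2$, since $\sO_C(1)$ is the canonical bundle. Consider the triples formed by such a $\xi$, a divisor in $|\xi(1)|$ and a divisor in $|\xi^{-1}(1)|$. They form an irreducible variety of dimension $5$. The sum of the two divisors is cut out by a plane conic, and each conic arises from finitely many triples. So the conic is smooth for a general triple. After translating $f$ by a general real point, we may assume that $f(B)$ avoids $0$ and that the conic is smooth for a general triple above $f(B)$.

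\textit{A Hermitian form.} Let $\xi$ now be the line bundle on $(B\times C)_{\bC}$ obtained by pulling back a Poincar\'e bundle by $f$. Since $f$ is a real morphism to $A$, the real line bundle $\xi\otimes\overline\xi$ is the pull-back of a line bundle $\mathcal D$ on $B$. The sheaf $\sV:=\pr_{1*}\xi(1)$ is locally free of rank $2$ on $B_{\bC}$. For local sections $q$ and $q'$ of $\sV$, the product $\langle q,q'\rangle:=q\overline{q'}$ is a section of $\mathcal D\otimes H^0(C_{\bC},\sO(2))$. We view it as a quadratic form in $x_0,x_1,x_2$. If $(q,q')$ is a local frame, then
\begin{equation}\label{disc}
\langle q,q'\rangle\langle q',q\rangle-\langle q,q\rangle\langle q',q'\rangle=cF,
\end{equation}
because the left side vanishes on $C$. Here $c$ is a section of a real line bundle on $B$. Changing the frames of $\sV$ and $\mathcal D$ multiplies it by a norm, so its sign on $B(\R)$ is well defined. If $q$ is a general rational section of $\sV$, the conic $\{\langle q,q\rangle=0\}\subset\bP^2_K$ is smooth. It follows that $c\neq0$: otherwise $\langle q,q\rangle$ would divide $\langle q,q'\rangle$, and $q'$ would be proportional to $q$.

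\textit{Choice of a section.} If $b\in B(\R)$ and $c(b)<0$, then $\langle q,q\rangle$ is definite for all non-zero $q\in\sV_b$, by (\ref{disc}) and because $F$ is positive. We claim that there is a section $q$, general in the above sense, such that $\langle q,q\rangle$ takes both signs on $\R^3$ whenever $c(b)>0$.

Suppose that $c(b)>0$. For each $x\in\R^3\setminus\{0\}$, the value $\langle\,,\rangle_x$ at $x$ is an indefinite Hermitian form on $\sV_b$. The sets
$$O_\pm:=\bigcup_x\{q\mid\pm\langle q,q\rangle_x>0\}$$
are unions of connected families of open discs in the $2$-sphere $\bP(\sV_b)$, hence are open and connected. They cover the sphere, as $\langle q,q\rangle\neq0$ if $q\neq0$. By the Mayer--Vietoris sequence, $O_+\cap O_-$ is non-empty and connected. So is the set $\Omega_b\subset\sV_b$ of vectors $q$ such that $\langle q,q\rangle$ takes both signs.

Next, let $b_0\in B(\R)$ be a zero of $c$. Choose a local section $q'$, a point $x$ and a trivialization of $\mathcal D$ such that $\langle q',q'\rangle_x>0$ at $b_0$. Complete $q'$ to an algebraic frame $(q_0,q')$ near $b_0$ with $\langle q_0,q'\rangle_x=0$. By (\ref{disc}),
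$$\langle q_0,q_0\rangle_x=-cF(x)/\langle q',q'\rangle_x.$$
At $b_0$, the form $\langle q_0,q_0\rangle$ is non-zero, and it is non-negative near $x$ by (\ref{disc}). So it is positive at some point. Consequently, there is a neighbourhood of $b_0$ on which $q_0+c\delta\in\Omega_b$ whenever $c(b)>0$ and $\delta$ is smaller than a fixed bound.

The sets $\Omega_b$ are non-empty and connected, and their union is open. As $B(\R)$ has dimension $1$, there is a continuous section $q^0$ of $\sV$ over $B(\R)$ that equals the chosen section $q_0$ near each zero of $c$, and that lies in $\Omega_b$ whenever $c(b)>0$. On an affine neighbourhood of $B(\R)$, choose a regular function $c_1$ that is divisible by $c$ and has the same real zeros. Choose also an algebraic section $q^1$ that is congruent to $q_0$ modulo $c_1$ at each of these zeros. By the Stone--Weierstrass theorem, the continuous section $(q^0-q^1)/c_1$ can be uniformly approximated by algebraic sections $q^2$. If the approximation is close enough and general, $q:=q^1+c_1q^2$ proves the claim.

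\textit{Lifting the conic.} Let $R_K:=\{\langle q,q\rangle=0\}\subset\bP^2_K$, and complete $q$ to a frame $(q,q')$ at the generic point of $B$. For all but finitely many $b\in B(\R)$, the fiber of $R_K$ at $b$ has a real point if and only if $c(b)>0$. By a theorem of Witt \cite{Witt}, a class in the Brauer group of $K$ that vanishes at all but finitely many real points is zero. So $R_K$ is the conic of the quaternion algebra $(-1,c)$. Hence $c=\varphi\overline\varphi$ for a rational function $\varphi$ on $R_{K(\sqrt{-1})}$. Composing $\varphi$ with a general $K$-automorphism of $R_K$, we may assume that $\varphi$ and $\overline\varphi$ are invertible along $R_K\cap C_K$.

By (\ref{disc}), the formula $w/u=\langle q,q'\rangle/\varphi$ lifts $R_K$ to a family of conics on $X$. Its intersection with $\Pi$ projects isomorphically onto the scheme $\{\langle q,q\rangle=\langle q,q'\rangle=0\}$. This scheme has length $4$ and contains the divisor of $q$ on $C$, so it is equal to this divisor. Thus $f_z$ is a translate of $f$.
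\end{proof}

\begin{thm}\label{thquartic}
If $F$ is a positive real quartic form that defines a smooth plane curve, then $X_F$ is universally $\CH_0$-trivial.
\end{thm}

\begin{proof}
De Gaay Fortman \cite{dGF} proved that on a real abelian threefold, every conjugation-invariant integral Hodge class in $H^4(-,\Z(2))$ is the class of a real $1$-cycle. This applies to the minimal class of $A$, which has degree $3$ with respect to $\theta$. So $A$ contains an integral real curve of odd degree. This curve is geometrically integral, as its degree would otherwise be even. Apply Proposition \ref{proplift} to its normalization, and then Proposition \ref{propodd}.
\end{proof}

\end{document}
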